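# Classification of non-simple KK-contractible and $\mathcal Z_0$-stable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elliott, Gong, Lin and Niu classified the simple, separable, stably projectionless, KK-contractible C\*-algebras of finite nuclear dimension by their scaled trace cones. We remove the assumption of simplicity. We then allow arbitrary K-theory: for all separable nuclear $A$, the algebras $A\otimes\mathcal Z_0$ are classified by the scaled trace cone and ideal-related KK-theory, without the UCT. Both results come from structure theorems, valid for all separable C\*-algebras, which reduce them to the known $\mathcal O_\infty$-stable and $\mathcal W$-stable classifications.

## 1. Introduction

Let $\mathcal Z$ be the Jiang–Su algebra and $\mathcal W$ the Razak–Jacelon algebra. Let $\mathcal Z_0$ be the simple, monotracial, stably projectionless algebra of [GL], with $K_0=\mathbb Z$ and $K_1=0$. It is KK-equivalent to $\mathbb C$.

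Let $T(A)$ be the compact cone of lower semicontinuous traces $A_+\to[0,\infty]$, not necessarily densely finite [ERS]. Its *scale* is $\Sigma_A(\tau)=\sup\{\tau(a):0\le a\le1\}$. For $C=\mathcal K,\mathcal Z,\mathcal W,\mathcal Z_0$ we make the standard identification of $T(A)$ with $T(A\otimes C)$ by $\tau\mapsto\tau\otimes\tau_C$.

The idempotents of $T(A)$ are the traces that are $0$ on a closed ideal and $\infty$ off it. An isomorphism of topological cones $\gamma:T(B)\to T(A)$ therefore identifies the ideal lattices, and makes both $A$ and $B$ tight C\*-algebras over $X=\operatorname{Prim}A$. We call $\gamma$ **admissible** if $A$ and $B$ are then $KK(X)$-equivalent. For simple algebras this just means that $A$ and $B$ are KK-equivalent.

### Previous results

* Elliott, Gong, Lin and Niu [EGLN, Theorem 7.5] classified the simple, separable, stably projectionless, KK-contractible algebras of finite nuclear dimension by $(T(A),\Sigma_A)$. By [CE], finite nuclear dimension can be replaced by nuclearity and $\mathcal Z$-stability.
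* Gong and Lin [GL] classified $A\otimes\mathcal Z_0$ for simple $A$ of finite nuclear dimension satisfying the UCT. They later treated all simple stably projectionless algebras with these two properties [GL4]. Without the UCT, Castillejos, Debets and Szabó [CDS] showed that simple separable nuclear $\mathcal Z_0$-stable algebras are isomorphic if they are trace-preservingly homotopy equivalent.
* Kirchberg classified the separable nuclear $\mathcal O_\infty$-stable algebras up to stable isomorphism by ideal-related KK-theory; see Gabe [G1].
* A 2026 preprint of OpenAI [O1] answers a question of Robert: $T(A)$ classifies $A\otimes\mathcal W\otimes\mathcal K$ for all separable nuclear $A$.

The last theorem concerns stable algebras that are already presented with a tensor factor $\mathcal W$. It does not say which algebras have such a factor, and that factor destroys all K-theory. We address both points.

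### New results

**Theorem A.** *Let $A$ and $B$ be separable nuclear C\*-algebras, each $\mathcal Z$-stable or of finite nuclear dimension, all of whose closed ideals are KK-contractible. Let $\gamma:T(B)\to T(A)$ be an isomorphism.*

1. *$\gamma$ is induced by an isomorphism $A\otimes\mathcal K\to B\otimes\mathcal K$.*
2. *If $A$ and $B$ have no nonzero unital quotient and $\Sigma_A\circ\gamma=\Sigma_B$, then $\gamma$ is induced by an isomorphism $A\to B$.*

For simple stably projectionless algebras, part 2 is [EGLN, Theorem 7.5]. The condition on quotients cannot be dropped, as $\mathcal O_2$ and $\mathcal O_2\otimes\mathcal K$ show. It is also not enough that $A$ and $B$ themselves be KK-contractible, as $C_0(0,1]\otimes\mathcal W$ and $C_0(0,1]\otimes\mathcal Z_0$ show.

**Theorem B.** *Let $A$ and $B$ be any separable nuclear C\*-algebras, and let $\gamma:T(B)\to T(A)$ be an isomorphism.*

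1. *$\gamma$ is induced by an isomorphism $A\otimes\mathcal Z_0\otimes\mathcal K\to B\otimes\mathcal Z_0\otimes\mathcal K$ if and only if it is admissible.*
2. *$\gamma$ is induced by an isomorphism $A\otimes\mathcal Z_0\to B\otimes\mathcal Z_0$ if and only if it is admissible and $\Sigma_A\circ\gamma=\Sigma_B$.*

The ideal structure and K-theory are arbitrary, and finite and infinite subquotients may occur together. Up to stable isomorphism, the classified algebras include those of Kirchberg's theorem and those of [O1].

Theorem B also improves the simple case. Two simple separable nuclear $\mathcal Z_0$-stable algebras are isomorphic exactly when they are KK-equivalent and have isomorphic scaled cones. This removes the UCT from the classification of $A\otimes\mathcal Z_0$ in [GL], and it implies the theorem of [CDS].

The two structure theorems do not assume nuclearity. Below, $\sim$ denotes approximate unitary equivalence.

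**Theorem C (absorption).** *A separable C\*-algebra $A$ satisfies $A\cong A\otimes\mathcal W$ if and only if $A$ is $\mathcal Z$-stable, $A$ has no nonzero unital quotient, and $A\otimes\mathcal O_\infty$ is $\mathcal O_2$-stable. The isomorphism can then be chosen to induce the standard identification of trace cones.*

**Theorem D (gluing).** *Let $A$ and $B$ be separable and stable. Put $D=\mathcal Z_0\otimes\mathcal K$ and $\mathcal W_s=\mathcal W\otimes\mathcal K$. Suppose that*
$$\alpha:A\otimes\mathcal O_\infty\to B\otimes\mathcal O_\infty,\qquad\beta:A\otimes\mathcal W_s\to B\otimes\mathcal W_s$$
*are isomorphisms with $\alpha\otimes\mathrm{id}_{\mathcal W_s}\sim\beta\otimes\mathrm{id}_{\mathcal O_\infty}$. Then there is an isomorphism $\Phi:A\otimes D\to B\otimes D$ with*
$$\Phi\otimes\mathrm{id}_{\mathcal O_\infty}\sim\alpha\otimes\mathrm{id}_D,\qquad\Phi\otimes\mathrm{id}_{\mathcal W_s}\sim\beta\otimes\mathrm{id}_D.$$

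**Dependence on preprints.** Theorems C and D use only published results. Theorems A and B also use the preprint [O1]. For simple algebras, [EGLN], [CE] and the Kirchberg–Phillips theorem can replace it. The preprint [O2] is used only for the finite nuclear dimension alternative in Theorem A.

**Credit for ideas.** Stable uniqueness theorems originate in [L] and [DE]. We derive ours from Pimsner's Fock space construction [P]. Splitting $\mathrm{id}_{\mathcal Z_0}$ into a small part and a part factoring through $\mathcal W$ follows [GL] and [CDS]. The path into a Razak algebra in Section 5 is modelled on [EGLN, Theorem 7.4]. Section 6 adapts arguments of Robert [Ro2] and of [CEI].

## 2. Conventions and quoted results

Write $\mathcal O=\mathcal O_\infty$, and keep the notation $D$ and $\mathcal W_s$. Tensor factors are permuted without comment, and $B^+$ is the unitization of $B$.

### 2.1 Distances

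A *tuple* is a finite indexed family. Operations on tuples are entrywise, and $\|x\|=\max_i\|x_i\|$. For tuples $x,y$ in $B$ put
$$d(x,y)=\inf_u\|uxu^*-y\|,$$
where $u$ runs over the identity component of the unitary group of $M(B)$.

Such a $u$ is a product of exponentials. It is therefore a strict limit of unitaries in the identity component of $U(B^+)\cap(1+B)$, and we may use these instead. It follows that the pseudometric $d$ is contracted by \*-homomorphisms. Also $d(x\otimes G,y\otimes G)\le d(x,y)$ for a finite set $G$ of contractions, where $x\otimes G=(x_i\otimes g)_{i,g}$.

For maps $\varphi,\psi$ from a set to $B$, write $\varphi\sim\psi$ if $d(\varphi|_F,\psi|_F)=0$ for all finite $F$. For sequences of maps, write $(\varphi_n)\sim(\psi_n)$ if $d(\varphi_n|_F,\psi_n|_F)\to0$ for all finite $F$.

Suppose $B$ is separable and stable. Then the unitary group of $M(B)$ is connected [CH], and $sxs^*\sim x$ for every isometry $s\in M(B)$. Put $x\oplus y=t_1xt_1^*+t_2yt_2^*$, where $t_1,t_2\in M(B)$ are isometries with $t_1t_1^*+t_2t_2^*=1$. Write $N\cdot x$ for the $N$-fold sum. Up to $\sim$, this operation is well defined, associative and commutative, and is respected by \*-homomorphisms and tensor products. Moreover,
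$$d(x\oplus x',y\oplus y')\le\max\{d(x,y),d(x',y')\}.$$

### 2.2 The model algebras

By [EGLN] and [GL],
$$\mathcal W\otimes C\cong\mathcal W\quad(C=M_n,\mathcal Z,\mathcal W,\mathcal Z_0),\qquad\mathcal Z_0\otimes\mathcal Z\cong\mathcal Z_0\otimes\mathcal Z_0\cong\mathcal Z_0.$$

We use Robert's theorem [Ro1, Theorem 1.0.1]. Let $S$ be stably isomorphic to a sequential inductive limit of one-dimensional NCCW complexes with trivial $K_1$, and let $C$ have stable rank one. Then $\mathrm{Cu}^\sim$ classifies \*-homomorphisms $S\to C$ up to approximate unitary equivalence. A Cu-morphism is realized whenever it sends the class of a strictly positive element of $S$ below that of $C$.

For $C=\mathcal W,\mathcal Z_0,\mathcal Z$ one has $\mathrm{Cu}^\sim(C)=K_0(C)\sqcup(-\infty,\infty]$. Order and addition are determined by the pairing of $K_0$ with the trace ([Ro1, §6.2], [RS, §6]). This pairing is zero for $\mathcal W$ and $\mathcal Z_0$. The unitizations of all three algebras, and of their stabilizations, have connected unitary groups. We obtain the following.

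**(R1)** For $C,C'\in\{D,\mathcal W_s\}$, the $\sim$-classes of nonzero \*-homomorphisms $\varphi:C\to C'$ correspond bijectively to $\operatorname{Hom}(K_0(C),K_0(C'))\times(0,\infty)$. The second coordinate is the number $t$ with $\tau_{C'}\varphi=t\tau_C$.

**(R2)** Trace-preserving \*-homomorphisms $\mathcal W\to\mathcal W$ and $\mathcal W\to\mathcal Z$ exist and are unique up to $\sim$. Fix one such map $j:\mathcal W\to\mathcal Z$.

**(R3)** Let $n\ge2$ and let $e\in M_n$ be a rank one projection. Give the Razak algebra
$$R_n=\{f\in C([0,1],M_n):f(0)=c1,\ f(1)=c(1-e)\text{ for some }c\in\mathbb C\}$$
the trace $\int_0^1\operatorname{tr}f(t)\,dt$. There is a trace-preserving \*-homomorphism $R_n\to\mathcal W$ (see the proof of [EGLN, Theorem 7.4]). Trace-preserving \*-homomorphisms $R_n\to\mathcal Z$ are unique up to $\sim$.

For the uniqueness statements with target $\mathcal Z$, note that the unitized maps are injective. The Cuntz class of a positive element of $\mathcal Z\otimes\mathcal K$ is determined by its rank and by whether $0$ is isolated in its spectrum. So the trace determines the map on $\mathrm{Cu}^\sim$.

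Let $\lambda_{k,t}:D\to D$ have invariant $(k,t)\in\mathbb Z\times(0,\infty)$. Let $\mu:D\to\mathcal W_s$ preserve the trace, let $\nu_t:\mathcal W_s\to D$ scale it by $t$, and put $\nu=\nu_1$. By (R1),
$$\lambda_{1,1}\sim\mathrm{id},\quad\lambda_{k,t}\oplus\lambda_{l,s}\sim\lambda_{k+l,t+s},\quad\nu_t\mu\sim\lambda_{0,t},\quad\lambda_{k,1}\otimes\mathrm{id}_{\mathcal W_s}\sim\mathrm{id}.\tag{1}$$
Also by (R1), the flip on $\mathcal W_s\otimes\mathcal W_s$ is approximately inner.

Let $\kappa_k$ be a nonzero endomorphism of $\mathcal O$ that multiplies $K_0$ by $k$, with $\kappa_1=\mathrm{id}$. The Kirchberg–Phillips theorem gives $D\otimes\mathcal O\cong\mathcal O\otimes\mathcal K$ and $\mathcal W\otimes\mathcal O\cong\mathcal O_2\otimes\mathcal K$. Nonzero endomorphisms of these algebras are determined up to $\sim$ by $K_0$ [G1, Theorems B and D]. Hence, for stable $B$,
$$\begin{gathered}(\mathrm{id}_B\otimes\kappa_k)\oplus(\mathrm{id}_B\otimes\kappa_l)\sim\mathrm{id}_B\otimes\kappa_{k+l},\\ \lambda_{k,t}\otimes\mathrm{id}_{\mathcal O}\sim\mathrm{id}_D\otimes\kappa_k,\qquad\mathrm{id}_{\mathcal W_s}\otimes\kappa_0\sim\mathrm{id}.\end{gathered}\tag{2}$$

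Finally, let $S$ be $\mathcal Z$, $\mathcal O$ or $\mathcal O_2$, and let $C$ be separable and $S$-stable. By [TW], the map $c\mapsto c\otimes1_S$ is equivalent to an isomorphism $C\to C\otimes S$. If $C$ is unital, any two unital \*-homomorphisms $S\to C$ are approximately unitarily equivalent.

### 2.3 Non-simple results

These are used only in Section 7. All algebras here are separable and nuclear.

**(K)** (Kirchberg; [G1, Theorem G].) For stable, $\mathcal O$-stable, tight $X$-algebras, every invertible $KK(X)$-class is induced by an $X$-equivariant isomorphism. This isomorphism is unique up to asymptotic unitary equivalence.

**(G)** (Gabe [G2].) An $\mathcal O$-stable algebra is $\mathcal O_2$-stable if and only if all its closed ideals are KK-contractible.

**(T)** ([O1], the main theorem and the refinement stated after it.) Every isomorphism $T(B)\to T(A)$ is induced by an isomorphism $A\otimes\mathcal W_s\to B\otimes\mathcal W_s$.

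**(N)** ([O2].) An algebra of finite nuclear dimension with no nonzero elementary ideal subquotient is $\mathcal Z$-stable.

## 3. Removing a tensor factor $\mathcal O_\infty$

Let $s_1,s_2,\dots$ be the generators of $\mathcal O$. On the Fock space $\bigoplus_{k\ge0}(\ell^2)^{\otimes k}$, let $L_i$ be the creation operators, $\Omega$ the vacuum vector and $e$ the projection onto $\mathbb C\Omega$. Define representations of $\mathcal O$ by
$$\pi_0(s_i)=L_i,\qquad\pi_1(s_i)=L_i(1-e).$$
Then $\pi_0(1)=1$, $\pi_1(1)=1-e$, and $\pi_0(c)-\pi_1(c)\in\mathcal K$ for all $c\in\mathcal O$.

We also write $\pi_i$ for $\mathrm{id}_B\otimes\pi_i$. For a unitary $u\in1+B\otimes\mathcal O$, put $u_i=1+\pi_i(u-1)$. These are unitaries, $u_0-u_1\in B\otimes\mathcal K$, and $u_1$ acts as the identity on the corner given by $1\otimes e$.

We will *truncate* as follows. A unitary in $1+C\otimes\mathcal K$ can be approximated in norm by unitaries in $1+C\otimes P\mathcal KP$, with $P\ge e$ a projection of finite rank. The same holds uniformly along a path of unitaries. The approximants commute with $P$, so a strict norm inequality can then be compressed by $P$.

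**Lemma 1.** *Let $x,y$ be tuples in a separable C\*-algebra $B$, and put $p=1-s_1s_1^*\in\mathcal O$.*

(a) *If $B$ is stable and $d(x\otimes1_{\mathcal O},y\otimes1_{\mathcal O})<\delta$, then $d(x\oplus N\cdot x,\ y\oplus N\cdot x)<2\delta$ for some $N\geq1$.*

(b) *If $d(x\otimes1_{\mathcal O},x\otimes p)<\delta$, then for some $n\ge2$ there is a unitary $U\in M_n(B^+)$, homotopic to $1$, with $\|U(x\otimes1_n)U^*-x\otimes(1_n-e)\|<2\delta$.*

*Proof.* (a) Choose $u\in1+B\otimes\mathcal O$ with $\|u(x\otimes1)u^*-y\otimes1\|<\delta$. Applying $\pi_0$ and $\pi_1$ gives
$$u_0(x\otimes1)u_0^*\approx_\delta y\otimes1,\qquad u_1\big(y\otimes e+x\otimes(1-e)\big)u_1^*\approx_\delta y\otimes1.$$
So the unitary $u_1^*u_0\in1+B\otimes\mathcal K$ conjugates $x\otimes1$ to within $2\delta$ of $y\otimes e+x\otimes(1-e)$. Now truncate.

(b) Choose $u$, homotopic to $1$ in $1+B\otimes\mathcal O$, with $\|u(x\otimes1)u^*-x\otimes p\|<\delta$. Then
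$$u_0(x\otimes1)u_0^*\approx_\delta x\otimes\pi_0(p),\qquad u_1(x\otimes(1-e))u_1^*\approx_\delta x\otimes\pi_1(p).$$
Here $\pi_0(p)=1-L_1L_1^*$ and $\pi_1(p)=\pi_0(p)-e+L_1eL_1^*$. The unitary $w\in1+\mathcal K$ that exchanges $\Omega$ and $L_1\Omega$ conjugates the first projection to the second.

Thus $u_1^*(1\otimes w)u_0$ conjugates $x\otimes1$ to within $2\delta$ of $x\otimes(1-e)$. Paths from $u$ and $w$ to $1$ connect this unitary to $1$ in $1+B^+\otimes\mathcal K$. Now truncate. ∎

**Lemma 2.** *Let $B$ be separable and stable. Let $x,x'$ be tuples in $B\otimes\mathcal O$ and $y$ a tuple in $B$, with $d(x\oplus x',y\otimes1)<\delta$. Then there are a tuple $z$ in $B$ and $N\ge1$ such that*
$$d\big(z\otimes1,\ x\oplus N\cdot(y\otimes1)\big)<2\delta.$$

*Proof.* Put $\mathcal E=\pi_0(\mathcal O)+\mathcal K$. Consider the unital \*-homomorphisms $\sigma_0,\sigma_1:\mathcal O\to\mathcal E\otimes\mathcal O$ given by
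$$\sigma_0(c)=\pi_0(c)\otimes1,\qquad\sigma_1(c)=e\otimes c+\pi_1(c)\otimes1.$$
There are unitaries $v_m\in\mathcal E\otimes\mathcal O$ with $\operatorname{Ad}v_m\circ\sigma_0\to\sigma_1$.

Let $r$ be the endomorphism of $\mathcal E\otimes\mathcal O$ induced by $\mathcal E\to\mathcal E/\mathcal K\cong\pi_0(\mathcal O)$. Since $r\sigma_0=r\sigma_1=\sigma_0$, the unitaries $r(v_m)$ asymptotically commute with the image of $\sigma_0$. Replacing $v_m$ by $v_mr(v_m)^*$, we may assume that $v_m\in1+\mathcal K\otimes\mathcal O$.

Replace $x$ and $x'$ by $x\oplus0$ and $0\oplus x'$. Then $x=qxq$ and $x'=(1-q)x'(1-q)$ for a projection $q\in M(B)$. Choose a unitary $u\in1+B\otimes\mathcal O$ with $\|u(x+x')u^*-y\otimes1\|<\delta$, and put
$$b=u_1(\pi_0(x)+\pi_1(x'))u_1^*,\qquad k=u_1(\pi_0(x)-\pi_1(x))u_1^*.$$
Then $k$ lies in $B\otimes\mathcal K$, and
$$b=k+\pi_1(u(x+x')u^*)\approx_\delta k+y\otimes(1-e).$$

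Define unitaries
$$V_m=(u_1\otimes1)\big(q\otimes v_m+(1-q)\otimes1\big)(u_1\otimes1)^*\in1+M(B)\otimes\mathcal K\otimes\mathcal O.$$
Let $x_e$ be the copy of $x$ in $B\otimes e\otimes\mathcal O$. Then
$$V_m(b\otimes1)V_m^*\longrightarrow x_e+\pi_1(u(x+x')u^*)\otimes1.$$
So for large $m$,
$$\big\|V_m\big((k+y\otimes(1-e))\otimes1\big)V_m^*-\big(x_e+y\otimes(1-e)\otimes1\big)\big\|<2\delta.$$
Perturb $k$ and $V_m$ so that $k$ and $V_m-1$ are supported under a projection $P\ge e$ of finite rank $N+1$, and compress by $P$. The tuple $z=k+y\otimes(P-e)$ in $M_{N+1}(B)\cong B$ has the required property. ∎

## 4. The gluing theorem

**Proposition 3 (uniqueness).** *Let $x,y$ be tuples in a separable stable C\*-algebra $B$, and let $G\subset D$ be a finite set of contractions. Then*
$$d(x\otimes G,y\otimes G)\le2\,d(x\otimes1_{\mathcal O},y\otimes1_{\mathcal O})+d(x\otimes\mu(G),y\otimes\mu(G)).$$

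*Proof.* Take $\delta>d(x\otimes1,y\otimes1)$ and $\delta'>d(x\otimes\mu(G),y\otimes\mu(G))$. Let $N$ be given by Lemma 1(a), and put
$$t=\tfrac1{N+2},\qquad\lambda=\lambda_{1,t},\qquad\lambda'=\lambda_{-N,t},\qquad\lambda''=\nu_{1-t}\mu.$$
By (1), $\lambda''\sim N\cdot\lambda\oplus\lambda'$ and $\mathrm{id}_D\sim\lambda\oplus\lambda''$. In the next display $g$ ranges over $G$, and the subscripts bound the distance $d$:
$$\begin{aligned}x\otimes g&\sim\big[(x\oplus N\cdot x)\otimes\lambda(g)\big]\oplus\big[x\otimes\lambda'(g)\big]\\&\approx_{2\delta}\big[(y\oplus N\cdot x)\otimes\lambda(g)\big]\oplus\big[x\otimes\lambda'(g)\big]\\&\sim\big[y\otimes\lambda(g)\big]\oplus\big[x\otimes\lambda''(g)\big]\\&\approx_{\delta'}\big[y\otimes\lambda(g)\big]\oplus\big[y\otimes\lambda''(g)\big]\ \sim\ y\otimes g.\end{aligned}$$
The last estimate holds because $\mathrm{id}_B\otimes\nu_{1-t}$ contracts $d$. ∎

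**Proposition 4 (existence).** *Let $A,B$ be separable, with $B$ stable. Let $\alpha:A\to B\otimes\mathcal O$ and $\theta:A\to B$ be \*-homomorphisms with $\theta\otimes1_{\mathcal O}\sim(\mathrm{id}_B\otimes\kappa_0)\alpha$. Then there is a \*-homomorphism $\varphi:A\otimes D\otimes D\to B\otimes D\otimes D$ with*
$$\varphi\otimes1_{\mathcal O}\sim\alpha\otimes\mathrm{id}_{D\otimes D},\qquad\varphi\otimes\mathrm{id}_{\mathcal W_s}\sim\theta\otimes\mathrm{id}_{D\otimes D\otimes\mathcal W_s}.$$

*Proof.* Let $A_0\subset A$ be a dense \*-subalgebra with a countable linear basis $(a_i)$. Tensor products of linear maps are defined on algebraic tensor products. Put $\alpha_k=(\mathrm{id}\otimes\kappa_k)\alpha$. By (2),
$$\alpha\oplus\alpha_{-1}\sim\alpha_0\sim\theta\otimes1,\qquad\alpha\oplus N\cdot\alpha_0\sim\alpha\quad(N\ge1).$$

*Step 1: approximating $\alpha$.* Apply Lemma 2, with $\delta=1/n$, to the restrictions of $\alpha,\alpha_{-1},\theta$ to $\{a_i:i\le n\}$. Extend the resulting tuple by zero on the other basis vectors. This gives linear maps $\zeta_n:A_0\to B$ with
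$$(\zeta_n\otimes1_{\mathcal O})\sim\alpha.$$
In particular, $(\zeta_n)$ is pointwise bounded.

*Step 2: correcting the $\mathcal W$-part.* By (2), $\alpha\otimes\mathrm{id}_{\mathcal W_s}\sim\alpha_0\otimes\mathrm{id}_{\mathcal W_s}$. Hence
$$(\zeta_n\otimes\mathrm{id}_{\mathcal W_s}\otimes1_{\mathcal O})\sim\theta\otimes\mathrm{id}_{\mathcal W_s}\otimes1_{\mathcal O}.$$
Let $(w_l)$ be dense in $\mathcal W_s$. Choose finite sets $F_n$ increasing to $\{a_i\otimes w_l\}$, so slowly that the distance between these two maps on $F_n$ tends to $0$. Applying Lemma 1(a) on $F_n$ gives integers $N_n$ with
$$\big((\zeta_n\oplus N_n\cdot\theta)\otimes\mathrm{id}_{\mathcal W_s}\big)\sim\big(((N_n+1)\cdot\theta)\otimes\mathrm{id}_{\mathcal W_s}\big).$$
By pointwise boundedness, this holds on all of $A_0\odot\mathcal W_s$.

Put $t_n=1/(N_n+1)$ and define
$$\eta_n=(\zeta_n\oplus N_n\cdot\theta)\otimes\lambda_{1,t_n}:A_0\odot D\to B\otimes D.$$
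Using (2) for the first line and (1) for the second, we get
$$\begin{aligned}(\eta_n\otimes1_{\mathcal O})&\sim(\alpha\otimes\lambda_{1,t_n})\sim\alpha\otimes\mathrm{id}_D,\\(\eta_n\otimes\mathrm{id}_{\mathcal W_s})&\sim(\theta\otimes\lambda_{N_n+1,1}\otimes\mathrm{id}_{\mathcal W_s})\sim\theta\otimes\mathrm{id}_{D\otimes\mathcal W_s}.\end{aligned}\tag{3}$$

*Step 3: passing to a limit.* Let $F\subset A_0\odot D$ and $G\subset D$ be finite. By (3) and Proposition 3,
$$d(\eta_n(F)\otimes G,\ \eta_m(F)\otimes G)\to0\qquad(n,m\to\infty).$$
Fix a dense \*-subalgebra $S\subset A_0\odot D\odot D$ of countable dimension. Pass to a subsequence such that the $n$th and $(n+1)$st of the maps $\eta_n\otimes\mathrm{id}_D$ have distance less than $2^{-n}$ on the first $n$ basis vectors of $S$. After successive unitary conjugations, these maps converge pointwise on $S$ to a linear map $\varphi$.

By (3), $\varphi$ satisfies the two required equivalences on $S$ and on $S\odot\mathcal W_s$. The first shows that $\varphi\otimes1$ is a pointwise limit on $S$ of unitary conjugates of the \*-homomorphism $\alpha\otimes\mathrm{id}$. So $\varphi$ is contractive, multiplicative and \*-preserving. It extends to the completion, and the equivalences extend by continuity. ∎

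**Proof of Theorem D.** Put
$$\theta=(\mathrm{id}_B\otimes\nu)\,\beta\,(\mathrm{id}_A\otimes\mu):A\otimes D\to B\otimes D.$$
The compatibility of $\alpha$ and $\beta$, together with (1) and (2), gives
$$\theta\otimes\mathrm{id}_{\mathcal O}\sim\alpha\otimes\nu\mu\sim\big((\mathrm{id}_B\otimes\kappa_0)\alpha\big)\otimes\mathrm{id}_D.$$
The flip on $\mathcal W_s\otimes\mathcal W_s$ is approximately inner, so in $\theta\otimes\mathrm{id}_{\mathcal W_s}$ we may let $\beta$ act on the other copy of $\mathcal W_s$. Hence
$$\theta\otimes\mathrm{id}_{\mathcal W_s}\sim\beta\otimes\nu\mu\sim\beta\otimes\mathrm{id}_D.$$

Apply Proposition 4 to $\theta$ and the restriction of $\alpha\otimes\mathrm{id}_D$ to $A\otimes D\otimes1_{\mathcal O}$. We claim that the resulting map $\varphi:A\otimes D^{\otimes3}\to B\otimes D^{\otimes3}$ satisfies
$$\varphi\otimes\mathrm{id}_{\mathcal O}\sim\alpha\otimes\mathrm{id},\qquad\varphi\otimes\mathrm{id}_{\mathcal W_s}\sim\beta\otimes\mathrm{id}.\tag{4}$$
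The second equivalence is immediate. Proposition 4 gives the first after composition with $\iota:c\mapsto c\otimes1_{\mathcal O}$. This suffices, because a \*-homomorphism $\sigma:C\otimes\mathcal O\to C'\otimes\mathcal O$ is determined up to $\sim$ by $\sigma\iota$. Indeed, the two factor embeddings $\mathcal O\to\mathcal O\otimes\mathcal O$ are equivalent, so $\sigma\otimes1_{\mathcal O}\sim(\sigma\iota)\otimes\mathrm{id}_{\mathcal O}$. Moreover, the embedding $C'\otimes\mathcal O\to C'\otimes\mathcal O\otimes\mathcal O$ is equivalent to an isomorphism.

The pair $(\alpha^{-1},\beta^{-1})$ is also compatible, so it gives a map $\psi$ in the other direction. By (4), both $\psi\varphi$ and $\varphi\psi$ become equivalent to the identity after tensoring with $\mathcal O$, and also after tensoring with $\mathcal W_s$. Proposition 3 now gives
$$\psi\varphi\otimes\mathrm{id}_D\sim\mathrm{id},\qquad\varphi\psi\otimes\mathrm{id}_D\sim\mathrm{id}.$$
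By Elliott's intertwining argument [Rø1, Corollary 2.3.4], $\varphi\otimes\mathrm{id}_D$ is equivalent to an isomorphism. Transport it along an isomorphism $D^{\otimes4}\cong D$ to obtain $\Phi$. The stated properties follow from (4). ∎

## 5. The absorption theorem

**Proof of Theorem C.** The conditions are necessary. The algebra $\mathcal W$ is $\mathcal Z$-stable, $\mathcal W\otimes\mathcal O\cong\mathcal O_2\otimes\mathcal K$, and every quotient of $A\otimes\mathcal W$ has the form $(A/I)\otimes\mathcal W$.

Assume now that the conditions hold. We show that
$$J=\mathrm{id}_A\otimes j:A\otimes\mathcal W\to A\otimes\mathcal Z$$
is approximately unitarily equivalent to an isomorphism. The same is true of $a\mapsto a\otimes1_{\mathcal Z}$, and both maps induce the standard identifications of traces. So this will prove the theorem.

Fix a tuple $x=(x_i)$ in $A$ and $\delta>0$.

*Step 1: $d(x\otimes1_{\mathcal O},x\otimes p)=0$.* The algebra $A\otimes\mathcal O$ is separable and purely infinite. Its nonzero quotients $(A/I)\otimes\mathcal O$ are non-unital, so it is stable [KR, Theorem 4.24].

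The projections $p\otimes1$ and $1$ are equivalent in $\mathcal O\otimes\mathcal O_2$. Hence $x\otimes1\otimes1\sim x\otimes p\otimes1$ in the stable algebra $A\otimes\mathcal O\otimes\mathcal O_2$. The embedding of $A\otimes\mathcal O$ in this algebra is equivalent to an isomorphism, which proves the claim.

*Step 2: there is a tuple $y$ in $A\otimes\mathcal W$ with $d(x\otimes1_{\mathcal Z},J(y))<\delta$.* By Lemma 1(b), there is a unitary path $U(t)$ in some $M_n(A^+)$, with $U(0)=1$, such that
$$c=x\otimes(1-e)-U(1)(x\otimes1)U(1)^*$$
has norm less than $\delta$. Let
$$E=\{f\in C([0,1],M_n):f(0)\in\mathbb C1\}\supset R_n.$$
Then $U$ is a unitary in $A^+\otimes E$ that is homotopic to $1$. The formula $x'(t)=U(t)(x\otimes1)U(t)^*+tc$ defines a tuple in $A\otimes R_n$, and $d(x\otimes1_E,x')<\delta$ in $A\otimes E$.

Take a trace-preserving $k:R_n\to\mathcal W$ as in (R3). Let $h$ be the image under $k$ of the function $t\mapsto(1-|2t-1|)1_n$. Its spectral distribution is Lebesgue measure on $[0,1]$. Functional calculus in $h$ gives a \*-homomorphism
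$$C_0(0,1]\otimes M_n\to\mathcal W\otimes M_n\cong\mathcal W\xrightarrow{\ j\ }\mathcal Z.$$
Its unitization $\omega:E\to\mathcal Z$ pulls the trace back to $\int_0^1\operatorname{tr}$. By (R3), $\omega|_{R_n}\sim jk$. So $y=(\mathrm{id}\otimes k)(x')$ has the required property.

*Step 3: intertwining.* Choose isomorphisms
$$m:\mathcal Z\otimes\mathcal Z\to\mathcal Z,\qquad m_1:\mathcal W\otimes\mathcal Z\to\mathcal W,\qquad m_2:\mathcal Z\otimes\mathcal W\to\mathcal W.$$
By (R2), the isomorphism $\mathcal W\otimes\mathcal W\cong\mathcal W$, and strong self-absorption of $\mathcal Z$,
$$\begin{aligned}jm_1&\sim m(j\otimes\mathrm{id}_{\mathcal Z}),&m(1\otimes\cdot)&\sim\mathrm{id}_{\mathcal Z},\\m_1(\mathrm{id}_{\mathcal W}\otimes j)&\sim m_2(j\otimes\mathrm{id}_{\mathcal W}),&m_2(1\otimes\cdot)&\sim\mathrm{id}_{\mathcal W}.\end{aligned}$$

Let $G\subset\mathcal W$ and $H\subset\mathcal Z$ be finite sets of contractions with $j(G)\subset H$. For $z\in H$ put $\Psi(i,z)=(\mathrm{id}_A\otimes m_1)(y_i\otimes z)$. With $z$ ranging over $H$ and $w$ over $G$, Step 2 gives the following estimates for $d$:
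$$\begin{aligned}J\Psi(i,z)&\sim(\mathrm{id}\otimes m)(J(y_i)\otimes z)\approx_\delta x_i\otimes m(1\otimes z)\sim x_i\otimes z,\\\Psi(i,j(w))&\sim(\mathrm{id}\otimes m_2)(J(y_i)\otimes w)\approx_\delta x_i\otimes m_2(1\otimes w)\sim x_i\otimes w.\end{aligned}$$
So there are unitaries $u\in1+A\otimes\mathcal Z$ and $u'\in1+A\otimes\mathcal W$ with
$$\|u(x_i\otimes z)u^*-J\Psi(i,z)\|<\delta,\qquad\|u'\Psi(i,j(w))u'^*-x_i\otimes w\|<\delta.$$
Then $v=J^+(u')u$ satisfies
$$\operatorname{dist}\big(v(x_i\otimes z)v^*,\,J(A\otimes\mathcal W)\big)<\delta,\qquad\|[v,J(x_i\otimes w)]\|<2\delta.$$
The data $x,G,H,\delta$ were arbitrary, and $J$ is injective. The one-sided intertwining criterion [Rø1, Proposition 2.3.5] therefore shows that $J$ is approximately unitarily equivalent to an isomorphism. ∎

## 6. Recovering the scale

Our algebras may have purely infinite subquotients, so they need not have stable rank one. The next lemma is a sufficient substitute.

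**Lemma 5.** *For any C\*-algebra $A$, every element of $A\otimes\mathcal Z_0$ is a norm limit of invertible elements of $M(A\otimes\mathcal Z_0)$.*

*Proof.* We first construct, for each $n$, a nilpotent contraction $S\in\mathcal Z$ with $d_\tau(1-S^*S)\le1/n$.

Let $S_m\in M_m$ be the nilpotent shift. The matrices $S_n\otimes1_{n+1}$ and $1_n\otimes S_{n+1}$ are direct sums of at most $n+1$ shifts. Each can be joined to a unitary conjugate of $S_{n(n+1)}$ by raising the missing weights from $0$ to $1$. Unitary orbits in a matrix algebra are connected, so we obtain a path of nilpotent contractions from $S_n\otimes1$ to $1\otimes S_{n+1}$. Along it, $1-S^*S$ has rank at most $n+1$. This path is an element of the dimension drop algebra $Z_{n,n+1}$, which embeds unitally in $\mathcal Z$.

The embedding $\mathcal Z_0\to\mathcal Z_0\otimes\mathcal Z$ is equivalent to an isomorphism. It therefore suffices to approximate $x\otimes1_{\mathcal Z}$ by invertibles, for $x$ in a dense subset of $A\otimes\mathcal Z_0$. Since $\mathcal Z_0$ is projectionless, we may assume that $x=(1\otimes f)x=x(1\otimes f)$, where $f\in\mathcal Z_0$ is a positive contraction orthogonal to some nonzero positive $g\in\mathcal Z_0$.

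Take $S$ as above with $1/n<d_\tau(g)$. The algebra $\mathcal Z_0\otimes\mathcal Z$ has strict comparison and stable rank one. By [CEI, Theorem 3], it contains an element $w$ with $w^*w=f^2\otimes(1-S^*S)$ and with $ww^*$ in the hereditary subalgebra generated by $g\otimes1$.

Put $r=f\otimes S+w$, viewed as a multiplier of $A\otimes\mathcal Z_0\otimes\mathcal Z$. Since $(f\otimes1)w=0$, we have
$$r^*r=f^2\otimes1,\qquad rw=0,\qquad(x\otimes1)r=x\otimes S.$$
It follows that $r^k=r(f\otimes S)^{k-1}$ and $(r(x\otimes1))^k=r(x^k\otimes S^{k-1})$. Hence $x\otimes1=r^*\cdot r(x\otimes1)$ is a product of two nilpotents. Each nilpotent is a limit of invertibles. ∎

**Lemma 6.** *Let $a,b\in C$ be Cuntz equivalent positive contractions, and put $A_1=\overline{aCa}$ and $B_1=\overline{bCb}$. Suppose that each of $A_1,B_1$ lies in the closure of the invertible elements of its multiplier algebra. Then there is an isomorphism $A_1\to B_1$ preserving every $\tau\in T(C)$.*

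*Proof.* For a contraction $x\in Y=\overline{bCa}$, put
$$\ell(x)=\|(1-x^*x)a\|,\qquad\rho(x)=\|(1-xx^*)b\|.$$
Fix such an $x$ and $\varepsilon>0$.

Since $b\precsim a$, there are contractions $y_k\in Y$ such that $(y_ky_k^*)$ is an approximate unit of $B_1$. Then $z_k=y_k^*x$ lies in $A_1$, and $|z_k|\to|x|$. Polar decomposition of nearby invertibles gives unitaries $u_k\in M(A_1)$ with $\|z_k-u_k|z_k|\|\to0$. For large $k$, the contraction $x'=y_ku_k\in Y$ satisfies
$$\rho(x')<\varepsilon,\qquad\|x'^*x-|x|\|<\varepsilon,\qquad\|x'|x|-x\|<\varepsilon.$$
Now use the identities
$$\begin{aligned}(x'-x)a&=x'(1-|x|)a+(x'|x|-x)a,\\(x'-x)^*b&=x'^*(1-xx^*)b+(x'^*x-|x|)x^*b+x^*(|x^*|-1)b,\\(1-x'^*x')a&=(1-|x|)a+(|x|-x'^*x)a+x'^*(x-x')a.\end{aligned}$$
They give
$$\|(x'-x)a\|\le\ell(x)+\varepsilon,\quad\|(x'-x)^*b\|\le2\rho(x)+\varepsilon,\quad\ell(x')\le2\ell(x)+2\varepsilon.$$

There is a symmetric construction, with $a$ and $b$ exchanged, which makes $\ell(x')<\varepsilon$. Start from $x_0=0$ and alternate the two constructions, with $\varepsilon=2^{-n}$ at step $n$. Then $\ell(x_n)$ and $\rho(x_n)$ are $O(2^{-n})$, and the sequences $(x_na)$ and $(x_n^*b)$ are Cauchy.

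Consequently $c\mapsto\lim x_ncx_n^*$ is an isomorphism $A_1\to B_1$, with inverse $c\mapsto\lim x_n^*cx_n$. For $c\ge0$ put $v=\lim x_nc^{1/2}$. Then $c=v^*v$ and its image is $vv^*$, so all traces are preserved. ∎

**Proposition 7.** *Let $A,B$ be separable and nuclear. Suppose that an isomorphism $\Phi:A\otimes D\to B\otimes D$ induces $\gamma$, and that $\Sigma_A\circ\gamma=\Sigma_B$. Then $\gamma$ is induced by an isomorphism $A\otimes\mathcal Z_0\to B\otimes\mathcal Z_0$.*

*Proof.* Choose strictly positive contractions $h_A\in A$, $h_B\in B$ and $h\in\mathcal Z_0$. In $C=B\otimes D$ put
$$a=\Phi(h_A\otimes h\otimes e_{11}),\qquad b=h_B\otimes h\otimes e_{11}.$$
The hypothesis on scales says that $d_\tau(a)=d_\tau(b)$ for all $\tau\in T(C)$.

Let $0<\varepsilon<\|h\|$. The rank $c_\varepsilon$ of $(h-\varepsilon)_+$ is less than $1$, because the spectrum of $h$ accumulates at $0$ and the trace is faithful. Also $(h_A\otimes h-\varepsilon)_+\le h_A\otimes(h-\varepsilon)_+$. Hence
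$$d_\tau((a-\varepsilon)_+)\le c_\varepsilon\,d_\tau(b)\qquad(\tau\in T(C)).$$

Since $C$ is $\mathcal Z$-stable, $\mathrm{Cu}(C)$ is almost unperforated [Rø2]. Since $C$ is exact, the functionals on $\mathrm{Cu}(C)$ are exactly the $d_\tau$ [ERS, §4]. The inequality therefore gives $(a-\varepsilon)_+\precsim b$ [ERS, Proposition 6.2].

Thus $a\precsim b$, and by symmetry $b\precsim a$. The hereditary subalgebras generated by $a$ and $b$ are $\Phi(A\otimes\mathcal Z_0\otimes e_{11})$ and $B\otimes\mathcal Z_0\otimes e_{11}$. Lemmas 5 and 6 finish the proof. ∎

## 7. Proofs of the classification theorems

**Proof of Theorem B.** The algebras $\mathcal Z_0$, $\mathcal K$ and $\mathcal O$ are simple, nuclear and KK-equivalent to $\mathbb C$. Tensoring with any of them preserves the ideal lattice and the $KK(X)$-equivalence class. Tensoring with $\mathcal Z_0$ also preserves the scale. This proves necessity in both parts.

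For sufficiency in part 1, let $\gamma$ be admissible. We may assume that $A$ and $B$ are stable. By (K), there is an $X$-equivariant isomorphism $\alpha:A\otimes\mathcal O\to B\otimes\mathcal O$. By (T), there is an isomorphism $\beta:A\otimes\mathcal W_s\to B\otimes\mathcal W_s$ inducing $\gamma$. Evaluating on the idempotent traces shows that $\beta$ is $X$-equivariant.

So $\alpha\otimes\mathrm{id}_{\mathcal W_s}$ and $\beta\otimes\mathrm{id}_{\mathcal O}$ are both $X$-equivariant isomorphisms
$$A\otimes\mathcal O\otimes\mathcal W_s\to B\otimes\mathcal O\otimes\mathcal W_s.$$
The $KK(X)$-group between these algebras is zero, since $\mathcal W_s$ is KK-contractible. By the uniqueness part of (K), the two isomorphisms are equivalent.

Theorem D now gives an isomorphism $\Phi:A\otimes D\to B\otimes D$ with $\Phi\otimes\mathrm{id}_{\mathcal W_s}\sim\beta\otimes\mathrm{id}_D$. Equivalent \*-homomorphisms induce the same map on lower semicontinuous traces, so $\Phi$ induces $\gamma$. This proves part 1.

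Part 2 follows from part 1 and Proposition 7. ∎

**Proof of Theorem A.** All ideal subquotients of $A$ and $B$ have zero K-theory, so none is a nonzero elementary algebra. By (N), both algebras are $\mathcal Z$-stable under either regularity hypothesis.

The closed ideals of $A\otimes\mathcal O$ are the algebras $I\otimes\mathcal O$, and these are KK-contractible. By (G), $A\otimes\mathcal O$ is $\mathcal O_2$-stable. The same holds for $B$.

Theorem C now gives
$$A\otimes\mathcal K\cong A\otimes\mathcal W_s,\qquad B\otimes\mathcal K\cong B\otimes\mathcal W_s,$$
compatibly with the identifications of trace cones. Part 1 follows from (T).

In part 2, Theorem C applies to $A$ and $B$ themselves. It gives
$$A\cong(A\otimes\mathcal W)\otimes\mathcal Z_0,\qquad B\cong(B\otimes\mathcal W)\otimes\mathcal Z_0,$$
again compatibly with traces. The algebras $A\otimes\mathcal W$ and $B\otimes\mathcal W$ are zero in $KK(X)$, so $\gamma$ is admissible for them. Part 2 of Theorem B completes the proof. ∎
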